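\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\BOX}{\rule{2mm}{2mm}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\length}{\operatorname{length}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{thm}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{conj}[lemma]{CONJECTURE}
\numberwithin{equation}{section}

\begin{document}

\title{On the canonical degree of curves\\ on arbitrary surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a minimal complex surface of general type, consider the curves $C$ of
geometric genus $g$ with $KC>10^6(g-1)$. They include all rational and
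elliptic curves. We show that the sum of their canonical degrees is at most
an explicit absolute constant times $K^2$. Nothing is assumed about the
irregularity or the Chern numbers. We prove an analogue for canonically
polarized manifolds of any dimension, and we show that Lu's bound
$KC\leq 4K^2$, for an elliptic curve on a surface of maximal Albanese
dimension, is attained.
\end{abstract}

\section{Introduction}

This paper bounds the canonical degree of every curve on every surface of
general type, linearly in the genus of the curve and the canonical volume of
the surface, with coefficients that do not depend on the surface.

In this introduction varieties are complex and projective. A curve $C$ is
reduced and irreducible, and $g(C)$ is the genus of its normalization. It is
called rational or elliptic if $g(C)$ is $0$ or $1$. For a smooth surface of
general type, $P$ denotes the positive part of the canonical divisor $K$,
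that is, the pullback of the canonical divisor of the minimal model, and
$\vol(K)=P^2$. S.~Lu \cite{Lu} proved that $PC\leq 4\vol(K)$ when the surface
has maximal Albanese dimension and $g(C)\leq 1$. At the price of a larger
constant, we remove both hypotheses and bound all the curves concerned at
once.

\begin{thm}\label{main}
Put $N=2\cdot 10^5$, $a=5N$ and $b=N^{5N}$. On every smooth projective
surface $S$ of general type,
$$\sum PC\leq b\,\vol(K),$$
where the sum runs over all curves $C\subset S$ with $PC>a\,(g(C)-1)$. In
particular, every curve in $S$ satisfies
$$PC\leq \max\{\,a\,(g(C)-1),\ b\,\vol(K)\,\}.$$
If $S$ has maximal Albanese dimension, the same holds with $N=40$.
\end{thm}

We remark that Mendes Lopes and Pardini \cite{MP} extended Lu's bound to
$KC\leq 4K^2+2g(C)-2$, on minimal surfaces of irregularity at least two, for
the curves whose image does not generate the Albanese variety. For arbitrary
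curves, Miyaoka \cite{Miy}, following \cite{Bog,LM}, gave explicit bounds
when $K^2>c_2$; their coefficients blow up as $c_2/K^2$ tends to one.
Yamanoi \cite{Yam} obtained bounds linear in the genus in the case of maximal
Albanese dimension, with constants depending on the variety.

We also remark that the finiteness of rational and elliptic curves on an
arbitrary surface of general type is now known. Guo, Hou and Xie
\cite[Theorem 1.1]{GHX1} deduce it from the work of OpenAI \cite{OAI} on
Vojta's conjecture, from which they also obtain degree bounds that are
uniform on open subsets of given families. The idea of attacking such
questions with Witt jets in place of ordinary jets is due to \cite{OAI}, and
we adopt it. We know that work only through the accounts in
\cite{GHX1,GHX2}. We use none of its statements, and our local lemmas may
well have counterparts there. What is new in Theorem~\ref{main}, to our
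knowledge, is that one pair of explicit constants serves for all surfaces
and that the dependence on the volume is linear.

\begin{cor}\label{cor}
A minimal surface of general type contains at most $(b+43)K^2$ rational and
elliptic curves. On a smooth surface of degree $e\geq 5$ in ${\mathbb P}^3$,
the degrees of all rational and elliptic curves add up to at most
$b\,e(e-4)$.
\end{cor}

The $3e^2$ lines of the Fermat surface show that the order $e^2$ is the
right one. Our argument is not confined to surfaces.

\begin{thm}\label{high}
For each $d\geq 2$ there are positive integers $a_d,b_d$ such that, on every
projective manifold of dimension $d$ with $K$ ample, one divisor in $|b_dK|$
contains all the curves $C$ with $KC>a_d\,(g(C)-1)$.
\end{thm}

Lu expected his constant $4$ to be sharp or nearly so, while the authors of
\cite{MP}, whose examples reach $KC=K^2$, thought it too large. The next
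result decides this point. It also shows that linear growth in the volume
cannot be improved, even for a single curve.

\begin{prop}\label{sharp}
For each $t\geq 1$ there is a minimal surface of maximal Albanese dimension
with $K^2=4t$ which contains an elliptic curve $C$ with $KC=4K^2$.
\end{prop}

Our constants $a$ and $b$ are surely far too large. The Shimura curves of
\cite{ACG} show only that $a$ cannot be less than $4$, and the natural
uniform version of the conjecture discussed there reads as follows.

\begin{conj}
Theorem~\ref{main} holds for every $a>4$, with $b$ depending only on $a$.
\end{conj}

We do not prove this. Our method needs jets of high order, and $a$ grows
with the order.\\

Here is a sketch of the proof. We fix finitely many of the curves and reduce
modulo a very large prime $p$, remembering the lifting to the Witt vectors.
The Riemann--Roch computation of Green and Griffiths \cite{GG} yields a
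function on the space of Witt jets with values in a negative power of $K$.
For reasons of degree, it has a large weighted multiplicity along the jets
of each of our curves. We study the locus of large multiplicity as in
Faltings' product theorem \cite{Fal}. If it dominated the surface, a proper
subvariety of the jet space would be tangent to two particular vector
fields. This is impossible, because their iterated $p$-th powers span the
tangent space. B\'ezout's theorem then bounds the degree of the image of the
locus, and the powers of $p$ cancel from this bound.

Section two sets up the jets and section three proves the key proposition,
both in arbitrary dimension. Section four contains the proofs of
Theorem~\ref{main} and its corollary, and section five those of
Theorem~\ref{high} and Proposition~\ref{sharp}.

\section{A filtration of functions on Witt jets}

Fix an integer $n\geq1$ and a prime $p$. Let $k=\overline{\mathbb F}_p$ and
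let $W$ be its ring of Witt vectors. Smooth $W$-schemes are written
$\cX,\cU,\cC$ and their special fibers $X,U,C$. The absolute Frobenius is
written $F$.

For a $k$-algebra $B$, an element of $W_{n+1}(B)$ is a vector
$w=(w_0,\dots,w_n)=\sum V^i[w_i]$. We give the $i$-th component the
{\em order} $p^i$. Then $(w\pm w')_i$ is a homogeneous polynomial of order
$p^i$ in the components of $w$ and $w'$, while $(ww')_i$ is homogeneous of
order $p^i$ in those of $w$ and of $w'$ separately. Moreover
\begin{equation}\label{VV}
V^i[x]\cdot V^l[y]=V^{i+l}[x^{p^l}y^{p^i}].
\end{equation}
Hence the kernel of $w\mapsto w_0$ is nilpotent. The same facts show that,
if $B_0\subset B_1\subset\cdots$ are additive subgroups of $B$ with
$1\in B_0$ and $B_sB_t\subset B_{s+t}$, then
\begin{equation}\label{ring}
\Lambda=\{\,w\ |\ w_i\in B_{ip^i}\ \mbox{for all}\ i\,\}
\quad\mbox{is a subring of}\ W_{n+1}(B).
\end{equation}

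Let $\cX$ be smooth of relative dimension $d$. A {\em chart} is an open set
$\cU\subset\cX$ with an \'etale map $x=(x_1,\dots,x_d)$ to
${\mathbb A}^d_W$. The operators $\partial^{(\beta)}=\partial^\beta/\beta!$
act on $\cO_\cU$. If two points $\xi,\xi'$ of $\cU$ with values in a
$W$-algebra agree modulo a nilpotent ideal, we have Taylor's formula
\begin{equation}\label{taylor}
\varphi(\xi)=\sum_\beta(\partial^{(\beta)}\varphi)(\xi')\,
\big(x(\xi)-x(\xi')\big)^\beta .
\end{equation}

The space of Witt jets \cite{Gre,Bui} is the $k$-scheme $J\cX$ with
$J\cX(B)=\cX(W_{n+1}(B))$. It is functorial in $\cX$ and it projects to $X$.
A function $\varphi$ on $\cU$, evaluated at the universal point, gives a
Witt vector $(\varphi_0,\dots,\varphi_n)$ of functions on $J\cU$. Since
points lift uniquely along \'etale maps,
$$J\cU=U\times{\mathbb A}^{dn},$$
the coordinates of the second factor being the components $x_{j,i}$,
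$1\leq i\leq n$, of the $x_j$. We call $i$ the {\em level} of $x_{j,i}$. We
give $x_{j,i}$ the {\em weight} $ip^i$, not to be confused with its order
$p^i$, and we give functions on $U$ the weight zero.

\begin{lemma}\label{trans}
For $i\geq1$, the polynomial $\varphi_i$ has weight at most $ip^i$, and
$\varphi_i-\sum_j(\partial_j\varphi)^{p^i}x_{j,i}$ involves only variables
of level less than $i$.
\end{lemma}

\noindent{\bf Proof:} We may take $\cU$ affine. Let $\Lambda$ be the ring
(\ref{ring}) for the filtration of $B=\cO(J\cU)$ by weight. It contains the
coordinates of the universal point $\xi$, and it maps onto $\cO(U)$ with
nilpotent kernel. By \'etaleness there is a point of $\cU(\Lambda)$ with
these coordinates which lifts the identity of $U$. By uniqueness this point
is $\xi$, whence the first assertion.

For the second, let $\xi'$ be obtained from $\xi$ by setting the variables
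of level at least $i$ equal to zero. Modulo $V^{i+1}$ we have
$x_j(\xi)-x_j(\xi')=V^i[x_{j,i}]$. So (\ref{taylor}) and (\ref{VV}) give
$\varphi(\xi)=\varphi(\xi')+V^i[\sum_j(\partial_j\varphi)^{p^i}x_{j,i}]$
modulo $V^{i+1}$. \BOX\\

It follows that the functions of weight at most $M$ form a vector bundle
$E_M=E_M(\cX)$ on $X$, and that these bundles are preserved by pulling back
along morphisms of smooth $W$-schemes.

The {\em multidegree} $\lambda$ of a monomial lists its degrees $\lambda_i$
in the variables of each level $i$. We compare multidegrees
lexicographically, starting from level $n$. By the lemma, this filters $E_M$
with the graded pieces
\begin{equation}\label{graded}
\Omega^\lambda=\bigotimes_i\Sym^{\lambda_i}(F^{i*}\Omega_X),
\qquad \lambda=(\lambda_1,\dots,\lambda_n),\quad \sum ip^i\lambda_i\leq M.
\end{equation}

We now define the multiplicity that we shall use. Let $z_1,\dots,z_d$ be
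Witt vectors whose components $z_{j,i}$, $0\leq i\leq n$, are
indeterminates. For $\xi\in J\cU(B)$, let $\xi+z\in J\cU(B[[z]])$ be the
unique point which reduces to $\xi$ at $z=0$ and has the coordinates
$x_j(\xi)+z_j$. Given a function $G$ on $J\cU$, we define functions
$G_\alpha$ and the {\em index} of $G$ at $\xi$ by
$$G(\xi+z)=\sum_\alpha G_\alpha(\xi)z^\alpha,\qquad
\ind_\xi G=\min\{\,\|\alpha\|\ |\ G_\alpha(\xi)\neq0\,\},$$
where $\|\alpha\|=\sum p^i\alpha_{j,i}$ is the order of $z^\alpha$.
Explicitly, a term $c\prod x_{j,i}^{a_{j,i}}$ of $G$, with $c\in\cO_U$,
contributes to $G(\xi+z)$ the series
\begin{equation}\label{expand}
\Big(\sum_\beta(\partial^{(\beta)}c)\prod_jz_{j,0}^{\beta_j}\Big)
\prod_{j,\ i\geq1}(x_j+z_j)_i^{\,a_{j,i}} .
\end{equation}
Let $D_{j,i}G$ be the coefficient of $z_{j,i}$ in $G(\xi+z)$. The $D_{j,i}$
are the vector fields on $J\cU$ induced by the invariant vector fields of
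the additive group $W_{n+1}^d$, and they form a basis of the tangent bundle.
Those of level greater than $i$ span the relative tangent bundle of the map
that forgets the variables of level greater than $i$.

Finally, suppose that $B$ is a field and that $\sigma=\ind_\xi G$ is finite.
Among the terms of order $\sigma$ in $G(\xi+z)$, keep those of the largest
multidegree $\lambda=(\lambda_0,\dots,\lambda_n)$, and read $z_{j,i}$ as
$F^{i*}dx_j$. This gives a nonzero element of the fiber of $\Omega^\lambda$
(which now has a factor of level zero), called the {\em leading form} of $G$
at $\xi$.

\begin{lemma}\label{index}
\begin{enumerate}
\item If $G$ has weight at most $M$, then so does every $G_\alpha$. Also
$\ind_\xi G_\alpha\geq\ind_\xi G-\|\alpha\|$.
\item $D_{j,i}^{\,p}=D_{j,i+1}$ for $i<n$.
\item The index and the leading form do not depend on the chart. Multiplying
$G$ by a unit preserves the index and multiplies the leading form by the
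value of the unit.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} Part 1 follows from the homogeneity of Witt addition,
applied to (\ref{expand}) and to the identity
$G((\xi+z')+z)=G(\xi+(z'+z))$.

For part 2 we work on the group $W_{n+1}$ and drop $j$. The vector field
$D_i^{\,p}$ is invariant and lowers the order of homogeneous polynomials by
$p^{i+1}$. It is therefore a constant multiple of $D_{i+1}$. Adding $V^i[z]$
to $x$ changes $x_i$ to $x_i+z$ and $x_{i+1}$ to
$x_{i+1}+(x_i^p+z^p-(x_i+z)^p)/p$. Thus $D_ix_i=1$ and
$D_ix_{i+1}=-x_i^{p-1}$, and the constant is
$D_i^{\,p}x_{i+1}=-(p-1)!=1$.

For part 3, let ${\mathfrak a}_s$ be the set of $w\in W_{n+1}(B[[z]])$ such
that all terms of $w_i$ have order at least $sp^i$, for every $i$. These are
ideals and ${\mathfrak a}_1^s\subset{\mathfrak a}_s$. In a second chart, the
point $\xi+z$ corresponds to an increment $\tilde z$. By (\ref{taylor}),
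$\tilde z\equiv Az$ modulo ${\mathfrak a}_2$, where
$A\in GL_d(W_{n+1}(B))$ is the Jacobian matrix at $\xi$. So $\tilde z_{j,i}$
equals $(Az)_{j,i}$ up to terms of order greater than $p^i$. Now
$(Az)_{j,i}$ is homogeneous of order $p^i$, and it equals
$\sum_l(A_{jl})_0^{p^i}z_{l,i}$ plus a polynomial in the variables of lower
level. Such a substitution preserves $\sigma$ and $\lambda$, and it acts on
the terms that we keep by the transition matrix of $\Omega^\lambda$. The
assertion on units is clear. \BOX

\section{The key proposition}

Throughout this section we fix the following data:
\begin{itemize}
\item[-] $\cX$ smooth and projective over $W$, with $X$ connected of
dimension $d$; $K$ its canonical bundle and $H=mK$, where $m\geq1$;
\item[-] sections $s_0,\dots,s_d$ of $H$ on $\cX$ without common zero, and
the Jacobian $r\in H^0(K+(d+1)H)$ of the resulting map to ${\mathbb P}^d_W$;
we assume that $r$ and $s_0$ cut out divisors $R$ and $H_0$ on $X$;
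\item[-] the chart $\cU=\{rs_0\neq0\}$ with $x_j=s_j/s_0$, and the variety
$J=J\cU$, of dimension $N=d(n+1)$;
\item[-] a positive multiple $M$ of $mNp^n$, the integer $\ell=M/N$, and a
nonzero section $\Phi$ of $E_M\otimes K^{-\ell}$ on $X$.
\end{itemize}
Note that $K$ is nef, and has positive degree on any curve meeting $U$. The
vector field $\partial/\partial x_j$ of ${\mathbb P}^d$ vanishes on the
hyperplane at infinity. Hence $(r/s_0)\partial_j$ is a regular vector field
on $\cX$ with values in $K+dH=(dm+1)K$.

\begin{lemma}\label{vanish}
Let $\cC$ be a smooth projective curve over $W$, with $C$ connected of genus
$g$. Let $f:\cC\to\cX$ be a morphism such that $f(C)$ is a curve meeting $U$
and $\deg f^*K>5N(g-1)$. Then every closed point of $f(C)\cap U$ lies below
a closed point of $J$ at which $\Phi$ has index greater than $\ell/(2dm+2)$.
\end{lemma}

\noindent{\bf Proof:} Let $\xi$ be the point of $J\cX$ that $f$ defines with
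values in the function field of $J\cC$, and let $\sigma=\ind_\xi\Phi$. The
index does not drop under specialization and $J\cC\to C$ is surjective. So
it is enough to bound $\sigma$, which we may suppose finite.

Take any chart of $\cC$ that maps into a chart of $\cX$ on which $K$ is
trivial. By Lemmas~\ref{trans} and~\ref{index}(1), the coefficients
$\Phi_\alpha(\xi)$ are regular sections of $E_M(\cC)$ there. By
Lemma~\ref{index}(3), the leading form is therefore a nonzero global section
of
$$E_M(\cC)\otimes f^*(\Omega^\lambda\otimes K^{-\ell}),\qquad
\sum p^i\lambda_i=\sigma.$$
By (\ref{graded}), the graded pieces of $E_M(\cC)$ are line bundles $K_C^e$
with $0\leq e\leq M$. The fields $(r/s_0)\partial_j$ give a map
$\Omega_X\to(K^{dm+1})^{\oplus d}$ which is an isomorphism on $U$, so that
$f^*\Omega^\lambda$ embeds in a direct sum of copies of
$f^*K^{(dm+1)\sigma}$. Thus, for some $e$ as above,
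$$\big((dm+1)\sigma-\ell\big)\deg f^*K+e(2g-2)\geq0.$$
The hypothesis gives $e(2g-2)\leq\frac25\ell\deg f^*K$. Hence
$(dm+1)\sigma\geq\frac35\ell$. \BOX

\begin{lemma}\label{poles}
After multiplication by a nowhere vanishing section of $K^\ell$ on $U$, the
section $\Phi$ becomes a function $Q$ on $J$ with the following property.
Each $Q_\alpha$ with $\|\alpha\|\leq M/2$ has degree at most $M/p^i$ in
$x_{j,i}$ for all $i\geq1$ and all $j$, and the poles of its coefficients
are bounded by the divisor $(2d+7)MH_0+MR$.
\end{lemma}

\noindent{\bf Proof:} Let $\cO$ be the local ring of $\cX$ at any closed
point of $X$, and let $O=\cO/p$. We trivialize $K$ there, so that $r$ and
the $s_j$ lie in $\cO$. Let $\varphi\in\cO$. We first show that
\begin{equation}\label{pole1}
r^{2|\beta|}\partial^{(\beta)}\varphi\in\cO,\qquad |\beta|=\sum\beta_j .
\end{equation}
As $r\partial_j$ preserves $\cO$, induction gives
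$r^{2|\beta|}\partial^\beta\varphi\in\cO$. So the element in (\ref{pole1})
lies in $\cO[1/p]\cap\cO[1/rs_0]$. This intersection is $\cO$, because $\cO$
is factorial and its prime element $p$ does not divide $rs_0$.

Next let $B$ be the polynomial ring over $O$ in the $x_{j,l}$ with $l\geq1$.
We claim that
\begin{equation}\label{pole2}
(rs_0)^{2ip^i}\varphi_i\in B.
\end{equation}
This says that $\varphi(\xi)\in\Lambda$, where $\xi$ is the universal point
of $J$ and $\Lambda$ is the ring (\ref{ring}) for the filtration
$B_t=(rs_0)^{-2t}B$ of $B[1/rs_0]$. By smoothness, the map $\cO\to O$ lifts
to a point $\xi':\cO\to W_{n+1}(O)$. In view of (\ref{taylor}) and
(\ref{pole1}), it suffices to show that
$r(\xi')^{-2}(x_j(\xi)-x_j(\xi'))$ belongs to $\Lambda$.

If $v\in W_{n+1}(B)$ has $v_0=0$, then $[rs_0]^{-2}v\in\Lambda$. Taking
$v=r(\xi')-[r]$, we see that $[r]^{-1}r(\xi')$ is $1$ plus a nilpotent
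element of $\Lambda$, and so is a unit of $\Lambda$. The same holds with
$s_0$ in place of $r$. The element in question is therefore a unit of
$\Lambda$ times $[rs_0]^{-2}v$, where
$$v=[s_0]\,x_j(\xi)\,s_0(\xi')-[s_0]\,s_j(\xi').$$
Since $[s_0]x_j(\xi)=(s_j,s_0^px_{j,1},\dots)$, we have $v\in W_{n+1}(B)$
and $v_0=0$. This proves (\ref{pole2}).

Apply (\ref{pole2}) to the coordinates of a chart around our point. As
$\Phi$ has weight at most $M$, it follows that $(rs_0)^{2M}\Phi$ is a
polynomial in the $x_{j,i}$ whose coefficients are regular on all of $X$.
They are sections of $eH$, where $e=2M(d+2)+(2M-\ell)/m\leq(2d+6)M$. We put
$Q=(rs_0)^{2M}\Phi/s_0^e$.

Near a point where $s_j\neq0$, a coefficient $c$ of $Q$ is $(s_j/s_0)^e$
times a regular function. By (\ref{pole1}) and the Leibniz rule, the poles
of $\partial^{(\beta)}c$ are bounded by $eH_0+2|\beta|R$. The second factor
in (\ref{expand}) is homogeneous of order at most $M$. So it has total
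degree at most $M$ in the $x_{j,0}$, and degree at most $M/p^i$ in
$x_{j,i}$. Only the $\beta$ with $|\beta|\leq\|\alpha\|$ contribute to
$Q_\alpha$, and the lemma follows. \BOX\\

Put $\tau=M/((2dm+2)N^2)$. For $0\leq\nu\leq N$, let $I_\nu\subset\cO_J$ be
the ideal generated by the $Q_\alpha$ with $\|\alpha\|\leq\nu\tau$. Its zero
set $Z_\nu$ is the locus where the index exceeds $\nu\tau$. Thus
$J\neq Z_0\supset\dots\supset Z_N$, and the points given by
Lemma~\ref{vanish} lie in $Z_N$.

For an irreducible closed set $Z\subset J$, define $e_0,\dots,e_n$ by the
condition that $e_0+\dots+e_i$ is the dimension of the image of $Z$ when the
variables of level greater than $i$ are forgotten. The codimension of $Z$ is
$c=\sum_{i\geq0}(d-e_i)$.

\begin{lemma}\label{mult}
Let $Z$ be an irreducible component of $Z_\nu$ that is contained in
$Z_{\nu+1}$. Then
$$\length(\cO_{J,Z}/I_\nu)\geq\frac{\tau^c}{c!}\prod_ip^{-i(d-e_i)}.$$
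If $e_0=d$, the right-hand side may be multiplied by $p$.
\end{lemma}

\noindent{\bf Proof:} Let $q$ be a general closed point of $Z$. The fiber
through $q$ of the $i$-th projection of $Z$ has dimension at least
$\sum_{l>i}e_l$. Hence the fields $D_{j,l}$ with $l>i$ span a subspace of
dimension at most $\sum_{l>i}(d-e_l)$ of the normal space to $Z$ at $q$. If
$t_i$ is the dimension of the subspace spanned by those with $l\leq i$, we
get
\begin{equation}\label{ti}
c-t_i\leq\sum_{l>i}(d-e_l).
\end{equation}

When $e_0=d$, this inequality is strict for $i=0$. Otherwise $t_0=0$, so
that the $D_{j,0}$ preserve the ideal of $Z$. Then so do their powers, and
by Lemma~\ref{index}(2) all the $D_{j,i}$ are tangent to $Z$. This
contradicts $Z\neq J$.

Choose among the $D_{j,i}$ a basis of the normal space, indexed by a set
$T$, which has $t_i$ members of level at most $i$ for every $i$. Summing
(\ref{ti}) gives
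\begin{equation}\label{levels}
\sum_{(j,i)\in T}i=\sum_{i\geq0}(c-t_i)\leq\sum_l l\,(d-e_l),
\end{equation}
with strict inequality if $e_0=d$.

The functions $z_{j,i}=(x_j-x_j(q))_i$ are local coordinates at $q$, dual at
$q$ to the $D_{j,i}$. In these coordinates the Taylor series of a function
$G$ is $G(q+z)$. The $z_t$ with $t\notin T$ restrict to local coordinates on
$Z$. As $q$ is general, $\cO_{J,q}/I_\nu$ is Cohen--Macaulay and supported
on $Z$. The associativity formula for multiplicities gives
$$\length(\cO_{J,Z}/I_\nu)=\dim_k\cO_{J,q}/(I_\nu,\ z_t\ |\ t\notin T).$$
Since $q\in Z_{\nu+1}$, every generator of $I_\nu$ has index greater than
$\tau$ at $q$, by Lemma~\ref{index}(1). So this dimension is at least the
number of monomials of order at most $\tau$ in the $z_t$ with $t\in T$. That
number is at least the volume $(\tau^c/c!)\prod_{(j,i)\in T}p^{-i}$ of the
corresponding simplex, and (\ref{levels}) concludes the proof. \BOX\\

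We now set
$$\Theta=(N!)^2\big((2dm+2)N^2\big)^N,\qquad
\Theta'=N\,2^N(3d+9)^d\,\Theta.$$
These numbers depend only on $d$, $m$ and $n$.

\begin{prop}\label{key}
Assume that $p>\Theta$. Then there are finitely many irreducible closed
subsets $Y\subsetneq X$ with
$$\sum_YH^{\dim Y}\cdot Y\leq\Theta'\,H^d$$
such that every curve $f(C)$ as in Lemma~\ref{vanish} is contained in one of
them.
\end{prop}

\noindent{\bf Proof:} Call $Z$ {\em stationary} if it satisfies the
hypothesis of Lemma~\ref{mult} for some $\nu<N$. Through any point of $Z_N$
there is an increasing chain of irreducible components of $Z_N,\dots,Z_0$.
Its $N+1$ members have dimensions between $0$ and $N-1$, so two consecutive
ones coincide. Hence the finitely many stationary subvarieties cover $Z_N$.
We take for the $Y$ the closures $Y_Z$ of their images in $X$. By
Lemma~\ref{vanish}, each $f(C)$ lies in one of these. It remains to bound
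their degrees and to see that none equals $X$.

For each stationary $Z$ we have $\dim Y_Z=e_0$. Choose a transcendence basis
$T'$ of $k(Z)$ over $k(Y_Z)$ which consists of $e_i$ variables of level $i$
for each $i\geq1$. Call $(\nu,e_0,T')$ the type of $Z$. There are at most
$N(d+1)2^{dn}\leq N2^N$ types, and the type determines $c$ and all the
$e_i$. We fix one type.

Embed $J$ in $\bar J=X\times({\mathbb P}^1)^{dn}$, and let $\eta_{j,i}$ be
the divisor $x_{j,i}=\infty$. By Lemma~\ref{poles}, the generators of
$I_\nu$ are sections of the nef divisor
$$L=(2d+7)MH_0+MR+\sum_{j,\ i\geq1}(M/p^i)\,\eta_{j,i}.$$
The first two terms add up to a numerical multiple of $H$ with coefficient
at most $(3d+9)M$.

General linear combinations $q_1,\dots,q_c$ of these generators form a
regular sequence in $\cO_{J,Z}$ for each $Z$ of our type. Intersect $\bar J$
successively with their divisors in $|L|$, discarding after each step the
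components that contain no such $Z$. All these intersections are proper. In
the resulting cycle, the closure $\bar Z$ has multiplicity
$\length\cO_{J,Z}/(q_1,\dots,q_c)\geq\length\cO_{J,Z}/I_\nu$.

Put $\omega=H^{e_0}\prod_{T'}\eta_{j,i}$, a product of nef divisors. The
discarded cycles are effective, so
\begin{eqnarray*}
\sum_Z\length(\cO_{J,Z}/I_\nu)\ \omega\cdot\bar Z&\leq&\omega\cdot L^c\\
&\leq& c!\,(3d+9)^{d-e_0}M^c\prod_ip^{-i(d-e_i)}\ H^d .
\end{eqnarray*}
Since $\bar Z$ is generically finite onto $Y_Z\times({\mathbb P}^1)^{T'}$,
we have $\omega\cdot\bar Z\geq H^{e_0}\cdot Y_Z$. When we insert
Lemma~\ref{mult}, the powers of $p$ cancel. As $(c!)^2(M/\tau)^c\leq\Theta$,
we obtain
$$\sum_ZH^{e_0}\cdot Y_Z\leq(3d+9)^{d-e_0}\,\Theta\,H^d.$$
If $e_0=d$, the additional factor in that lemma gives
$pH^d\leq\Theta H^d$, which is excluded because $H^d>0$. So $Y_Z\neq X$, and
we finish by summing over the types. \BOX

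\section{Proof of the main theorem}

A curve contracted by the map to the minimal model has $PC=0$. The other
curves keep their genus and their canonical degree under this map. So we may
assume that $S$ is minimal and $P=K$.

We recall three facts. First, $|5K|$ has no base point
\cite[Chapter VII]{BPV}. Three general sections $s_0,s_1,s_2$ of $H=5K$ thus
define a generically finite morphism to ${\mathbb P}^2$, with Jacobian $r$.
The divisor of $rs_0$ lies in $|21K|$, so its components contribute at most
$21K^2$ to the sum in the theorem.

Second, Noether's inequality $K^2\geq2p_g-4$ and the integrality of $p_g$
give $p_g\leq2K^2$. Hence $\chi(\cO_S)\leq3K^2$ and $c_2\leq35K^2$. If $S$
has maximal Albanese dimension, the Severi inequality
$K^2\geq4\chi(\cO_S)$, proved in \cite{Par}, gives $c_2\leq2K^2$.

Third, $\Omega_S$ is slope semistable with respect to $K$ \cite{Eno}. By the
restriction theorem \cite{Fle} on the canonical model, it remains semistable
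on a general smooth curve $\Gamma\in|m'K|$ for a suitable large $m'$. On a
complex curve, a semistable bundle of positive degree is ample \cite{Har}.
So $\Omega_S|_\Gamma$ is ample.\\

Let $C_1,\dots,C_s$ be any finite number of distinct curves with
$KC_l>5N(g(C_l)-1)$, none of them contained in the divisor of $rs_0$. Let
$f_l:\tilde C_l\to S$ be their normalizations. The surface, the sections
$s_j$, the curve $\Gamma$ and the maps $f_l$ are defined over a finitely
generated subring $A\subset{\mathbb C}$. After inverting an element of $A$,
we may assume that $A$ is smooth over $\mathbb Z$ and that, in every
geometric fiber,
\begin{itemize}
\item[-] $S$, $\Gamma$ and the $\tilde C_l$ are smooth, projective and
connected, $\Gamma\in|m'K|$, and $\Omega_S|_\Gamma$ is ample;
\item[-] the $s_j$ have no common zero;
\item[-] the $f_l$ are birational onto distinct curves, on which $rs_0$ does
not vanish identically.
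\end{itemize}
For every large prime $p$ there is a homomorphism $A\to k$, and it lifts to
$A\to W$ by smoothness. We take $d=2$, $m=5$, $n=N/2-1$ and such a prime
with $p>\Theta$. Base change gives a smooth projective surface $\cX$ over
$W$, and maps $f_l$ as in Lemma~\ref{vanish}. Genera and intersection
numbers are unchanged. Of the data of section three, only $\Phi$ is missing.

\begin{prop}\label{exist}
Put $h=\sum_{i=1}^n1/i$ and $h'=\sum_{i=1}^n1/i^2$. If
$$(h^2-2h+h')K^2>2h'c_2,$$
then $E_M\otimes K^{-M/N}$ has a nonzero section on $X$ for all large
multiples $M$ of $N$.
\end{prop}

\noindent{\bf Proof:} Let $\rho$ be the rank of $E_M$ and $\ell=M/N$.
Everything except $M$ is fixed. To a monomial $\prod x_{j,i}^{a_{j,i}}$ of
weight at most $M$, attach the numbers $u_j=\sum_ip^ia_{j,i}$. If
$\gamma_1,\gamma_2$ are the Chern roots of $\Omega_X$, then by
(\ref{graded}) those of $E_M$ are the classes $u_1\gamma_1+u_2\gamma_2$, one
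for each monomial. By Riemann--Roch,
$$\chi(E_M\otimes K^{-\ell})
=\frac12\sum(u_1\gamma_1+u_2\gamma_2-\ell K)^2+O(\rho M).$$

As $M\to\infty$, the points with the coordinates $y_{j,i}=ip^ia_{j,i}/M$
become equidistributed in the simplex $\{y\geq0,\ \sum y_{j,i}\leq1\}$, of
dimension $N-2$. On this simplex a coordinate has mean $1/(N-1)$, a product
of two different coordinates has mean $1/(N(N-1))$, and a square has twice
that mean. Since $u_j/M=\sum_iy_{j,i}/i$, the means of $u_j/M$,
$u_1u_2/M^2$ and $u_j^2/M^2$ tend to
$$\frac h{N-1},\qquad\frac{h^2}{N(N-1)},\qquad\frac{h^2+h'}{N(N-1)}.$$
Using $\gamma_1+\gamma_2=K$ and $\gamma_1\gamma_2=c_2$, we find
$$\frac2\rho\,\chi(E_M\otimes K^{-\ell})=\ell^2K^2+
\frac{(h^2-2h+h')K^2-2h'c_2}{N(N-1)}\,M^2+o(M^2).$$

It remains to bound $H^2$. Nef bundles are preserved by pullbacks,
quotients, extensions and tensor products, in any characteristic \cite{Bar}.
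So $E_M|_\Gamma$ is nef, by (\ref{graded}). The twist of its dual by a line
bundle of degree $t$ thus has no nonzero section if $t<0$. Consequently it
has at most $\rho(t+1)$ independent sections if $t\geq0$. By Serre duality,
filtering sections by their order of vanishing along $\Gamma$, we get
\begin{eqnarray*}
\dim H^2(E_M\otimes K^{-\ell})&\leq&
\sum_{j\geq0}\dim H^0\big(\Gamma,E_M^\vee\otimes K^{\ell+1-jm'}\big)\\
&\leq&\frac\rho2\,\ell^2K^2+O(\rho M).
\end{eqnarray*}
For large $M$ this is less than the Euler characteristic. \BOX\\

We always have $h'<1.65$. For $N=2\cdot10^5$ we have $h>12$, so that
$h^2-2h>120>69h'$, and the proposition applies because $c_2\leq35K^2$. For
$N=40$ we have $h>3.5$, so that $h^2-2h>5.25>3h'$, and it applies when
$c_2\leq2K^2$.

We may therefore use Proposition~\ref{key}. The reductions of the $C_l$ are
distinct members of the family of subvarieties $Y$ which it provides. Hence
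$\sum HC_l\leq\Theta'H^2$, that is, $\sum KC_l\leq5\Theta'K^2$. Since
$N!\leq(N/2)^N$, we have $\Theta'\leq225N(11N^4)^N$. The finite set of
curves was arbitrary, so the sum in Theorem~\ref{main} is at most
$$\big(21+1125N(11N^4)^N\big)K^2\leq N^{5N}K^2.\ \ \BOX$$

\noindent{\bf Proof of Corollary~\ref{cor}:} By the theorem, at most $bK^2$
rational or elliptic curves have $KC>0$. The curves with $KC=0$ are
$(-2)$-curves and are independent in cohomology. Their number is at most
$b_2(S)=c_2-2+4q\leq43K^2$, since $q\leq p_g\leq2K^2$. On a smooth surface
of degree $e$ in ${\mathbb P}^3$ we have $KC=(e-4)\deg C$ and
$K^2=e(e-4)^2$, which gives the second assertion. \BOX

\section{Higher dimensions and an extremal example}

\noindent{\bf Proof of Theorem~\ref{high}:} By \cite{Dem1}, $H=mK$ is very
ample for $m=12d^d+2$. Choose general sections $s_0,\dots,s_d$ of $H$, with
Jacobian $r$. As in section four, we can pass to a model $\cX$ over $W$, for
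any large $p$, on which $H$ is still very ample.

We first show that a section $\Phi$ exists for some $n$ depending only on
$d$. The argument is the concentration method of Demailly \cite{Dem2}, made
algebraic by Cadorel \cite{Cad} and used for Witt jets in \cite{OAI}.

The bundle $\Omega_X(2H)$ is globally generated, and its sections
$s_0^2dx_j$ define a flag over $U$. Let $X'\to X$ be the closure of the
graph of this flag in the flag bundle; we omit pullbacks to $X'$ from the
notation. Let $L_j$ be the determinant of the quotient of $\Omega_X(2H)$ by
the subbundle of rank $j$ on $X'$. Then $L_j$ is globally generated,
$L_0=K+2dH$, $L_d=0$, and $L_0-L_j$ is effective. The bundle $\Omega_X$ is
filtered on $X'$ with the line bundle quotients $A_j=L_{j-1}-L_j-2H$, whose
sum is $K$.

Put $L=L_0+\dots+L_{d-1}+2H$. Then the $L\pm A_j$ are nef, and $cK-L$ is
effective for $c=d(2dm+1)+2m$. In particular $L^iK^{d-i}\leq c^iK^d$. Fix a
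divisor $\Delta\in|L|$. By Fujita's vanishing theorem \cite{Fuj}, which
holds in any characteristic, there is an ample divisor $A_0$ whose sum with
any nef divisor has no higher cohomology on $X'$ or on $\Delta$.

Let $u_j$ and $h$ be as in Proposition~\ref{exist}, with $h>2$, and take $M$
so divisible that $w=h\ell$ is an integer. On $X'$, the twist of $E_M$ by
$A_0-2\ell K$ is filtered with one quotient
$$D=A_0+\sum u_jA_j-2\ell K=A_0+A-vL$$
for each monomial. Here
$$v=\sum_j|u_j-w|,\qquad
A=(w-2\ell)K+\sum_j\big(|u_j-w|L+(u_j-w)A_j\big).$$
The divisors $A-(w-2\ell)K$ and $wK+2vL-A$ are nef. Restrict $A_0+A$ to
$v\Delta$, and use the fact that $L$ is globally generated. Writing $h^0$
and $h^1$ for dimensions of cohomology, we get
\begin{eqnarray*}
h^0(D)-h^1(D)&\geq&h^0(X',A_0+A)-v\,h^0(\Delta,A_0+A)\\
&=&\frac1{d!}\big(A^d-d\,v\,A^{d-1}L\big)+O(M^{d-1})\\
&\geq&\frac{K^d}{d!}\big((w-2\ell)^d-d\,c\,v\,(w+2cv)^{d-1}\big)+O(M^{d-1}).
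\end{eqnarray*}

We average this over the monomials and let $M\to\infty$. The uniform law on
the simplex of dimension $dn$ is that of $(\varepsilon_{j,i}/\Sigma)$, where
the $\varepsilon_{j,i}$ are $dn$ out of $dn+1$ independent standard
exponential variables with sum $\Sigma$. So the limit law of $(u_j-w)/\ell$
is that of
$$\frac N\Sigma\Big(\sum_{i=1}^n\frac{\varepsilon_{j,i}-1}i
+h\,\frac{N-\Sigma}N\Big).$$
For $n\geq2$, the moment of order $2d$ of $N/\Sigma$ is
$N^{2d}(dn-2d)!/(dn)!$, which is bounded in terms of $d$. The sum over $i$
has mean zero and cumulants $(s-1)!\sum i^{-s}$ for $s\geq2$, which are
bounded independently of $n$. The last term has $L^{2d}$-norm
$O(h/\sqrt n)$. By the Cauchy--Schwarz inequality, the limits of the first
$d$ moments of $v/\ell$ are bounded in terms of $d$ alone.

The average of $h^0(D)-h^1(D)$ is therefore at least
$$\frac{\ell^dK^d}{d!}\big((h-2)^d-c'h^{d-1}+o(1)\big),$$
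where $c'$ depends only on $d$. Fix $n=n(d)$ so that $(h-2)^d>c'h^{d-1}$. As
$h^0-h^1$ is superadditive in short exact sequences, our twist of $E_M$ has
a nonzero section for large $M$. Moreover $\ell K-A_0$ is then effective.
Since $X'\to X$ is birational and $X$ is normal, we obtain $\Phi$.

Now put $a_d=5N$, and fix a multiple $t=(d+1)u$ of $d+1$ with
$t>d(2d+2)^d\Theta'$. On the complex manifold, Kodaira vanishing gives
$h^0(iH)=\chi(iH)$ for $i\geq1$. The $d$-th finite difference of this
polynomial at $u,2u,\dots,t$ is $u^dH^d$. Hence
$$h^0(tH)\geq2^{-d}u^dH^d>d\,t^{d-1}\Theta'H^d.$$

Take finitely many curves $C_l$ with $KC_l>a_d(g(C_l)-1)$, none contained in
the divisor of $rs_0$. Include their normalizations in the model, with
$p>\Theta$, in such a way that the map
$H^0(tH)\to\bigoplus H^0(\tilde C_l,tH)$ has the same rank over $k$ as over
$\mathbb C$. Over $k$ it factors through $\bigoplus H^0(Y,tH)$, with the $Y$
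of Proposition~\ref{key}. The degree of a nondegenerate projective variety
exceeds its codimension, so
$$h^0(Y,tH)\leq(tH)^{\dim Y}\cdot Y+\dim Y
\leq d\,t^{d-1}H^{\dim Y}\cdot Y.$$
The rank is thus less than $h^0(tH)$, and a nonzero complex section of $tH$
vanishes on all the $C_l$. As $H^0(tH)$ has finite dimension, one section
serves for all finite sets of such curves. Its product with $rs_0$ defines
the required divisor, with $b_d=(t+d+2)m+1$. \BOX\\

\noindent{\bf Proof of Proposition~\ref{sharp}:} Let $E_0$ be a smooth
complex elliptic curve. Send the two standard generators of
$\pi_1(E_0\setminus\{0\})$ to the permutations $(123)$ and $(12)(34)$. These
generate the alternating group, and their commutator is a double
transposition. We obtain a cover $B_0\to E_0$ of degree four, where $B_0$
has genus two and the fiber over $0$ consists of two double points.

Extend this cover to a morphism $\psi$ from the Jacobian
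${\mathbb C}^2/\Lambda\supset B_0$ to $E_0$. The monodromy is primitive, so
the cover factors through no nontrivial isogeny, and the fibers of $\psi$
are connected. Let $\Lambda_0\subset\Lambda$ be the lattice of a fiber.

The curve $B_0$ has $B_0^2=2$ and defines a unimodular alternating form on
$\Lambda$, which takes the value $\pm4$ on a basis of $\Lambda_0$. Thus
$\Lambda_0/2\Lambda_0$ is a Lagrangian subspace of $\Lambda/2\Lambda$. The
preimage of a complementary Lagrangian subspace is a sublattice of index
four, on which the form is even and which maps onto $\Lambda/\Lambda_0$.
Choose in it a sublattice $\Lambda'$ of index $t$ that still maps onto
$\Lambda/\Lambda_0$.

On $A={\mathbb C}^2/\Lambda'$, the preimage $E$ of $\psi^{-1}(0)$ is then a
connected elliptic curve. The preimage $B$ of $B_0$ is smooth and ample, and
$$B^2=8t,\qquad BE=16t,\qquad B|_E=2D$$
for a divisor $D$ on $E$. As the form is even on $\Lambda'$, we have
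$B\sim2L$ for a line bundle $L$. The restriction map on $2$-torsion line
bundles from $A$ to $E$ is surjective, since the lattice of $E$ is primitive
in $\Lambda'$. So we may choose $L$ in such a way that the $2$-torsion
bundle $L|_E(-D)$ is nontrivial.

Let $\alpha:S\to A$ be the double cover defined by $B\sim2L$. Then $S$ is
smooth, $K=\alpha^*L$ is ample and $K^2=2L^2=4t$. The normalization of
$C=\alpha^*E$ is the \'etale double cover of $E$ defined by $L|_E(-D)$,
which is connected. Hence $C$ is an elliptic curve, and
$$KC=2LE=16t=4K^2.\ \ \BOX$$

\end{document}
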